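\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{warn}[thm]{Warning}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Sn}{\mathbb{S}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\tQ}{\widetilde{Q}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
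\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{Linearizing the action of finite groups on Morava $E$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a formal group of height $n$ over a perfect field of characteristic $p$, let $M$ be its Dieudonn\'e module and let $E$ be the associated Morava $E$-theory. Let $G$ be a finite group of automorphisms of $H$. Hopkins conjectured that $E_*$ is $G$-equivariantly isomorphic to a completed localization of the symmetric algebra on $M$. We prove that this holds if and only if $G$ does not contain the quaternion group $Q_8$. In particular, it holds at all odd primes and all heights. This includes the action of $C_9$ at height $6$, which arises in the $3$-primary Kervaire invariant problem. If $G$ contains $Q_8$ and $n>2$, then no symmetric algebra, on generators in any degrees, describes the action. The positive result comes from a universal deformation with visible symmetry, in which a display takes the part played at height two by an elliptic curve.
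\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper takes a method from Beaudry's computation \cite{Be} at $n=p=2$ and applies it at all heights and primes. We first recall the problem and what is known about it, and then state our results.

\subsection{Background}

Let $k$ be a perfect field of characteristic $p$ and let $\W=W(k)$ be its ring of Witt vectors. Let $H$ be a one dimensional formal group of finite height $n$ over $k$. The Morava stabilizer group is $\Sn=\Aut_k(H)$, and the extended group $\G$ consists of the automorphisms of the pair $(k,H)$. The Morava $E$-theory of $(k,H)$ has coefficients
\[E_*\cong \W[\![u_1,\ldots,u_{n-1}]\!][u^{\pm1}],\qquad |u_i|=0,\quad |u|=-2,\]
and $\G$ acts on it. For a finite subgroup $G$ of $\G$, there is a spectral sequence
\[H^s(G,E_t)\Longrightarrow \pi_{t-s}E^{hG}.\]
To compute its $E_2$-term, one needs a usable description of the action of $G$ on $E_*$.

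Let $M$ be the covariant Dieudonn\'e module of $H$. It is a free $\W$-module of rank $n$ with operators $F$ and $V$, it carries an action of $\G$, and $M/VM=\Lie H$. Devinatz and Hopkins \cite{DH} described the action of $\Sn$ in terms of its linear action on $M$, at the cost of passing to a divided power envelope. The period map of Gross and Hopkins \cite{GH} is the rigid analytic form of their result. Both descriptions introduce denominators, and so lose the torsion in $H^*(G,E_*)$. Hopkins conjectured that, for finite groups, no denominators are needed.

Place $M$ in degree $-2$, choose $\gamma\in M\smallsetminus VM$ and let $\Delta=\prod_{g\in G}g\gamma$ in $\Sym_{\W}(M)$. The degree zero part of $\Sym_{\W}(M)[\Delta^{-1}]$ is the ring of functions on an affine open subset of $\mathbb{P}(M)$. Let $\n$ be the maximal ideal of the point $M\to M/VM$. Completions are taken in each degree separately.

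\begin{conj}[Hopkins, see \cite{Hi}]\label{conj}
For a finite subgroup $G$ of $\G$, there is a $G$-equivariant isomorphism of graded $\W$-algebras
\[\Sym_{\W}(M)[\Delta^{-1}]^{\wedge}_{\n}\cong E_*.\]
\end{conj}

The case $n=p-1$, for $p$ odd, goes back to Hopkins and Miller (see \cite{Na} and, for $p=3$, \cite{GHMR}). Gorbounov and Mahowald \cite{GM} related it to a family of plane curves, and Ravenel \cite{Ra} proposed such curves at the heights $f(p-1)$. Hill, Hopkins and Ravenel announced the conjecture for $G=C_p$ at these heights. We know of no published proof, and we do not use their result. For cyclic $2$-groups, Beaudry, Hill, Shi and Zeng \cite{BHSZ} describe the action by means of Real bordism. For larger cyclic $p$-groups at odd primes, the description has to our knowledge remained conjectural. Thus Belmont and Ray \cite{BR}, working towards the $3$-primary Kervaire invariant problem, compute the $E_2$-term for $C_9$ at height $6$ from a conjectural form of the action.

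Our model is the treatment of the group $G_{24}=Q_8\rtimes C_3$ at $n=p=2$ in \cite{Be}. Following Strickland, Beaudry does not solve for the action on a universal deformation chosen in advance. She starts from a family of elliptic curves on which the group visibly acts, and then checks that it is universal. In the appendix to that paper, Henn deduces that $E_*/2$ is a completed localization of a symmetric algebra. Her computation then exploits the fact that an invariant norm, the discriminant, is close to a Frobenius power of a generator \cite[\S4.3]{Be}.

We follow the same plan. We build a deformation over $\mathbb{P}(M)$ on which the group visibly acts, and we check afterwards that it is universal. In place of an elliptic curve we use one of Zink's displays. The display exists because a Frobenius power can again be traded for an invariant norm.

\subsection{Statement of Results}

Our main result decides the conjecture for every finite group.

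\begin{thm}\label{thm:main}
Let $G$ be a finite subgroup of $\G$. Conjecture \ref{conj} holds for $G$ if and only if $G\cap\Sn$ has no subgroup isomorphic to $Q_8$. In particular, it holds for all $G$ if $p$ is odd, or if $n\not\equiv 2$ modulo $4$.
\end{thm}

For cyclic groups, this takes the following explicit form.

\begin{cor}\label{cor:cyclic}
Let $g\in\Sn$ have order $q=p^r>1$ and write $n=fp^{r-1}(p-1)$. There are classes $x_{i,j}\in E_{-2}$, for $i\in\Z/q$ and $1\le j\le f$, such that $gx_{i,j}=x_{i+1,j}$ and
\[E_*\cong\Big(\W[x_{i,j}]\big/\big(\textstyle\sum_{l=0}^{p-1}x_{i+lq/p,\,j}\big)\Big)[\Delta^{-1}]^{\wedge}_{\n}.\]
Here $\Delta=\prod_i x_{i,1}$, and $\n$ is generated by $p$, the $x_{i,1}/x_{0,1}-1$ and the $x_{i,j}/x_{0,1}$ for $j>1$.
\end{cor}

For example, let $p=3$ and $n=6$. Then $E_*$ is a completed localization of $\W[x_0,\ldots,x_8]/(x_i+x_{i+3}+x_{i+6})$, and $C_9$ permutes the variables cyclically.

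In the quaternion case, the conjecture cannot be repaired at heights above two by changing the representation or its grading. Let $\m$ be the maximal ideal of $E_0$. A \emph{linear model} for the action of $Q_8$ is a finite dimensional graded $k[Q_8]$-module $U$, together with an equivariant map of graded $k$-algebras $\Sym_k(U)\to E_*/2$ which induces an isomorphism of the completed local rings at $\m E_*/2$ and at its inverse image.

\begin{thm}\label{thm:Q8}
Let $p=2$ and let $Q_8=\{\pm1,\pm\qi,\pm\qj,\pm\qk\}$ be a subgroup of $\Sn$.
\begin{enumerate}[(a)]
\item Let $B[u^{\pm1}]$ be the largest quotient ring of $E_*/2$ on which $Q_8$ acts trivially. The local ring $B$ has embedding dimension $(n-2)/2$ and Krull dimension at most $(n-2)/4$. If $n>2$, the action of $Q_8$ has no linear model.
\item If $n=2$, no unit in $E_{-2}/2$ is annihilated by $1+\qi+\qj+\qk$, although this operator annihilates $M/2M$.
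\end{enumerate}
\end{thm}

\begin{warn}
Part (b) concerns degree $-2$. At $n=p=2$, there is a linear model with generators in degree $+2$, namely the one in \cite[Appendix A]{Be}. By part (a), it has no analogue at any greater height. We do not provide a non-linear substitute at those heights.
\end{warn}

Theorem \ref{thm:main} reduces the computation of $H^*(G,E_*)$ to that of the cohomology of symmetric powers of $M$. Part (b) below recovers a computation announced by Hill, Hopkins and Ravenel.

\begin{cor}\label{cor:coh}
\begin{enumerate}[(a)]
\item If $G\cap\Sn$ does not contain $Q_8$, then $H^s(G,E_t)$ is the completion of $H^s(G,\Sym_{\W}(M)[\Delta^{-1}]_t)$ at the ideal $\n^G$.
\item If $p$ is odd, $C_p\subseteq\Sn$ and $n=f(p-1)$, the Tate cohomology is
\[\widehat H^*(C_p,E_*)\cong k[\![\mu_2,\ldots,\mu_f]\!][\Delta^{\pm1},b^{\pm1}]\otimes\Lambda(a_1,\ldots,a_f).\]
The $(s,t)$-degrees are $|\mu_j|=(0,0)$, $|\Delta|=(0,-2p)$, $|b|=(2,0)$ and $|a_j|=(1,-2)$.
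\end{enumerate}
\end{cor}

\subsection{Organization of the paper}

Section \ref{sec:E} recalls the facts on deformations and displays that we need, and describes the action to first order. In Section \ref{sec:red}, we reduce the positive half of Theorem \ref{thm:main} to a statement about a single element of order $p$. That statement is proved in Section \ref{sec:con}, which is the heart of the paper. Section \ref{sec:Q8} treats the quaternion group. Appendix \ref{sec:app} contains the proof of Corollary \ref{cor:coh}.

\subsection{Acknowledgements}

The overall strategy is borrowed from \cite{Be}, as are the formulas of Strickland used in Section \ref{sec:two}. Displays were brought into the study of Morava $E$-theory by Lawson \cite{La}. The description of a display in Lemma \ref{lem:Psi} follows Kisin and Pappas \cite[\S3.1]{KP}. Lemma \ref{lem:theta} is the first order part of the theorem of Devinatz and Hopkins. The decomposition of symmetric powers in the appendix is classical (see \cite{AF}).

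\section{Morava $E$-theory and Displays}\label{sec:E}

In this section, we fix conventions and recall Zink's theory. Throughout, $S$ is a complete noetherian local $\W$-algebra with residue field $k$.

\subsection{The universal deformation}

Let $R=E_0$ and let $\cH$ be the universal deformation of $H$ over $R$ \cite{LT}. Let $L=\Lie\cH$, so that $E_{-2t}=L^{\otimes t}$ and $u$ is a generator of $L$. For $g\in\G$, there is a unique pair consisting of an automorphism $\phi_g$ of $R$ and an isomorphism $h_g:\phi_g^*\cH\to\cH$ lifting $g$. These define the left action on $E_*$, with the conventions of \cite[\S2.4]{Be}.

\begin{defn}
Let $G\subseteq\Sn$. A \emph{$G$-symmetric deformation} over $S$ consists of a deformation $\cH'$ of $H$, an action of $G$ on the $\W$-algebra $S$, and isomorphisms $g^*\cH'\to\cH'$ which lift the elements $g$ and are compatible with composition.
\end{defn}

For such a deformation, the classifying map $R\to S$ and the induced map $L\to\Lie\cH'$ are $G$-equivariant. This follows from the uniqueness in the theorem of Lubin and Tate.

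\subsection{Displays}

Let $W(S)$ be the ring of Witt vectors, with Frobenius $\sigma$, Verschiebung $v$ and Teichm\"uller map $a\mapsto[a]$. It is a local ring with residue field $k$. It is a $\W$-algebra through the Cartier map $\W\to W(\W)\to W(S)$, which commutes with $\sigma$. Let $I_S=vW(S)$ be the kernel of $W(S)\to S$. Since $\sigma v=p$ and $v(a)v(b)=p\,v(ab)$,
\begin{equation}\label{eq:witt}
\sigma(I_S)=pW(S),\qquad I_S^2\subseteq pW(S).
\end{equation}

A \emph{display} over $S$ is a quadruple $(P,Q,F,F_1)$ of the following kind. The $W(S)$-module $P$ is free of finite rank. The submodule $Q$ admits a \emph{normal decomposition}
\[P=T\oplus K,\qquad Q=I_ST\oplus K.\]
The maps $F:P\to P$ and $F_1:Q\to P$ are $\sigma$-linear, the image of $F_1$ generates $P$, and $F_1(v(w)x)=wF(x)$ for $w\in W(S)$ and $x\in P$. A display is determined by the values of $F$ on a basis of $T$ and of $F_1$ on a basis of $K$. Base change is performed on these values. The display of $H$ over $k$ is $(M,VM,F,V^{-1})$.

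The following is contained in \cite[\S2.2, \S3.1 and Theorem 103]{Zi}. Zink's nilpotence condition holds automatically for liftings of the display of $H$.

\begin{thm}[Zink]\label{thm:zink}
\begin{enumerate}[(a)]
\item Liftings to $S$ of the display of $H$ are equivalent to deformations of $H$ over $S$. The equivalence is functorial and commutes with base change. The Lie algebra of the deformation is $P/Q$.
\item Suppose that $S$ is a $k$-algebra whose maximal ideal $\mathfrak a$ has square zero. For each lifting, there is a natural isomorphism $P/I_SP\cong M\otimes_{\W}S$. Let $e_1,\ldots,e_n$ be a basis of $M$ with $e_2,\ldots,e_n\in VM$. Isomorphism classes of liftings correspond bijectively to tuples $z_2,\ldots,z_n\in\mathfrak a$, by the rule that $Q/I_SP$ is spanned by the $e_i-z_ie_1$. The lifting attached to such a tuple has $P=M\otimes_{\W}W(S)$, with $T$ spanned by $e_1$ and $K$ by the $e_i-[z_i]e_1$. The value of $F$ on $e_1$ is the same as in $M$, and
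\[F_1(e_i-[z_i]e_1)=V^{-1}e_i.\]
\end{enumerate}
\end{thm}

In order to keep track of symmetries, we need a description of displays which does not depend on a normal decomposition. Let $\sigma^*P=W(S)\otimes_{\sigma,W(S)}P$ and write $x^\sigma=1\otimes x$. Let $\tQ\subseteq\sigma^*P$ be the submodule generated by the $y^\sigma$ for $y\in Q$. By (\ref{eq:witt}),
\begin{equation}\label{eq:tQ}
\tQ=p\,\sigma^*T\oplus\sigma^*K.
\end{equation}

\begin{lem}\label{lem:Psi}
Let $Q\subseteq P$ admit a normal decomposition and let $\Psi:\tQ\to P$ be a $W(S)$-linear isomorphism. Then $F_1(y)=\Psi(y^\sigma)$ and $F(x)=\Psi(px^\sigma)$ define a display. A semilinear automorphism of $(P,Q)$ which commutes with $\Psi$ commutes with $F$ and $F_1$.
\end{lem}

\begin{proof}
The image of $F_1$ generates $P$ because the $y^\sigma$ generate $\tQ$. Further, $(v(w)x)^\sigma=pw\,x^\sigma$, so that $F_1(v(w)x)=wF(x)$. The last claim is clear from the formulas.
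\end{proof}

We write $M^\sigma=\W\otimes_{\sigma,\W}M$, and we let $\tQ_0\subseteq M^\sigma$ be the span of the $y^\sigma$ for $y\in VM$. The display of $H$ arises from the isomorphism $\Psi_0:\tQ_0\to M$ given by $\Psi_0(y^\sigma)=V^{-1}y$. It commutes with $\Sn$.

\subsection{The action to first order}

Let $R_1=R/(p,\m^2)$ and $L_1=L\otimes_RR_1$.

\begin{lem}\label{lem:theta}
There is a $\G$-equivariant isomorphism of $k$-vector spaces $\theta:M/pM\to L_1$ which lifts the projection $M/pM\to\Lie H$. In the situation of Theorem \ref{thm:zink}(b), the classifying map $R\to S$ is surjective if the $z_i$ span $\mathfrak a$.
\end{lem}

\begin{proof}
Apply Theorem \ref{thm:zink}(b) to the universal deformation over $R_1$, and let $\theta$ be the composite $M/pM\to M\otimes_{\W}R_1\to L_1$. It is equivariant by naturality. Let $z_2^{\rm un},\ldots,z_n^{\rm un}$ be the associated tuple. Maps $R_1\to S$ correspond bijectively to tuples in $\mathfrak a$, so the $z_i^{\rm un}$ form a basis of $\m R_1$. Now $\theta(e_1)$ generates $L_1$ and $\theta(e_i)=z_i^{\rm un}\theta(e_1)$. Hence $\theta$ is bijective. The second claim holds because the classifying map sends $z_i^{\rm un}$ to $z_i$.
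\end{proof}

\section{The finite subgroups of the Morava stabilizer group}\label{sec:red}

The goal of this section is to reduce the positive half of Theorem \ref{thm:main} to a statement about one element of order $p$.

\subsection{Lifting the Dieudonn\'e module}

\begin{lem}\label{lem:lift}
Suppose that there is a $G$-equivariant $\W$-linear map $\iota:M\to L$ which lifts $\theta$. Then Conjecture \ref{conj} holds for $G$.
\end{lem}

\begin{proof}
Each $\iota(g\gamma)$ generates $L$. So $\iota$ extends to an equivariant map of graded algebras $\Sym_{\W}(M)[\Delta^{-1}]\to E_*$, which sends $\n$ into $\m$. Complete $e_1=\gamma$ to a basis of $M$ with $e_2,\ldots,e_n\in VM$. The completion of the source is
\[\W[\![e_2/e_1,\ldots,e_n/e_1]\!][e_1^{\pm1}].\]
By the proof of Lemma \ref{lem:theta}, the elements $\iota(e_i)/\iota(e_1)$ reduce to a basis of $\m/(p,\m^2)$. Therefore, the completed map is an isomorphism.
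\end{proof}

\subsection{The reduction to a subgroup of order $p$}\label{sec:redp}

Let $G_0=G\cap\Sn$ and let $G_1$ be the kernel of the action of $G_0$ on $\Lie H$. Then $G_1$ is a normal $p$-subgroup of $G$, and $G_0/G_1\subseteq k^\times$ has order prime to $p$. Since $G_1$ lies in a division algebra, it has at most one subgroup of order $p$. So it is either cyclic or a generalized quaternion group, and in the second case it contains $Q_8$. By Hewett \cite{He}, the group $Q_8$ occurs only if $p=2$ and $n\equiv2$ modulo $4$.

Let $C=\langle g\rangle\subseteq\Sn$ have order $p$ and let $N=1+g+\cdots+g^{p-1}$. The ring $\End(H)$ has no zero divisors and $(g-1)N=0$. Hence $N$ annihilates $M$.

\begin{prop}\label{prop:key}
The kernel of $N:L\to L$ surjects onto $L_1$.
\end{prop}

If $p=2$, then $g=-1$ acts on $L$ by $-1$ and there is nothing to prove. The case of odd $p$ is the subject of Section \ref{sec:con}.

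\begin{proof}[Proof of Theorem \ref{thm:main} when $G_1$ is cyclic]
We first find a $G_1$-equivariant lift $\iota_1:M\to L$ of $\theta$. If $G_1$ is trivial, any $\W$-linear lift will do. Otherwise, let $C\subseteq G_1$ be the subgroup of order $p$. The ring $\W[G_1]/(N)$ is obtained from $\W$ by adjoining a primitive $|G_1|$-th root of unity, so it is a discrete valuation ring. The module $M$ is torsion free over it, hence free. The kernel of $N$ on $L$ is a module over the same ring, and it surjects onto $L_1$ by Proposition \ref{prop:key}. So $\iota_1$ exists.

The group $G/G_0$ acts faithfully on $k$, and $|G_0/G_1|$ is a unit in $\W$. Hence there is a $w\in\W$ with $\sum_{h\in G/G_1}h(w)=1$. The map
\[\iota=\sum_{h\in G/G_1}h\circ(w\iota_1)\circ h^{-1}\]
is $\W$-linear and $G$-equivariant. It lifts $\theta$ because $\theta$ is equivariant. Now apply Lemma \ref{lem:lift}.
\end{proof}

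\begin{proof}[Proof of Corollary \ref{cor:cyclic}]
Take $G=\langle g\rangle$. As above, $M$ is free of rank $f$ over $\W[G]/(N)$. Choose a basis $\gamma_1,\ldots,\gamma_f$ with $\gamma_1\notin VM$. After subtracting $\W$-multiples of $\gamma_1$, we may assume that $\gamma_j\in VM$ for $j>1$. Let $x_{i,j}=\iota(g^i\gamma_j)$.
\end{proof}

\section{Construction of the symmetric deformation}\label{sec:con}

In this section, $p$ is odd and $C=\langle g\rangle\subseteq\Sn$ has order $p$.

\subsection{The linear model}

Let $f=n/(p-1)$. As in the last proof, choose a basis $\gamma_1,\ldots,\gamma_f$ of $M$ over $\W[C]/(N)$ such that $\gamma_1\notin VM$ and $\gamma_j\in VM$ for $j>1$. For $i\in\Z/p$, let $\gamma_{ij}=g^i\gamma_j$. These elements generate $M$ over $\W$, subject only to the relations
\begin{equation}\label{eq:rel}
\sum_{i\in\Z/p}\gamma_{ij}=0\qquad(1\le j\le f).
\end{equation}
Call $(i,j)$ \emph{basic} if $0\le i\le p-2$ and $(i,j)\ne(0,1)$. Then $\gamma_1$ and the basic $\gamma_{ij}$ form a $\W$-basis of $M$.

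From now on, $S$ is the completed local ring of $\mathbb{P}(M)$ at the point $M\to M/VM$, and $\cL$ is the restriction of $\mathcal O(1)$ to $S$. The group $C$ acts linearly on $M$, and hence on $S$ and on $\cL$. Let $x_{ij}\in\cL$ be the image of $\gamma_{ij}$ and let $t_{ij}=x_{ij}/x_{01}\in S$. Then $S$ is the power series ring over $\W$ on the $t_{i1}-1$ and the $t_{ij}$ with $j>1$, where the indices are basic. In particular, $W(S)$ has no $p$-torsion. The norm
\[\Delta=\prod_{i\in\Z/p}x_{i1}\]
is an invariant generator of $\cL^{\otimes p}$.

Our goal is the following result.

\begin{prop}\label{prop:sym}
There is a $C$-symmetric deformation over $S$ whose Lie algebra is equivariantly isomorphic to $\cL$, and whose classifying map $R\to S$ is an isomorphism.
\end{prop}

This implies Proposition \ref{prop:key}. Indeed, it identifies $L$ with $\cL$. The image of $M$ in $\cL$ is annihilated by $N$, and it maps isomorphically, modulo $p$, onto $\cL_1=\cL/(p,\m_S^2)\cL$. We prove Proposition \ref{prop:sym} in a series of lemmas.

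Let $P=M\otimes_{\W}W(S)$, with the diagonal action of $C$, and let $Q$ be the kernel of the equivariant map
\[P\to M\otimes_{\W}S\to\cL.\]
There is a normal decomposition in which $T$ is spanned by $\gamma_1$, and $K$ by the elements $\gamma_{ij}-[t_{ij}]\gamma_1$ for basic $(i,j)$. By (\ref{eq:tQ}), the submodule $\tQ$ of $\sigma^*P=M^\sigma\otimes_{\W}W(S)$ has the basis
\begin{equation}\label{eq:basis}
p\gamma_1^\sigma,\qquad \gamma_{ij}^\sigma-[t_{ij}]^p\gamma_1^\sigma\quad\text{for basic $(i,j)$}.
\end{equation}
By Lemma \ref{lem:Psi}, what we need is an equivariant isomorphism $\tQ\to P$.

\subsection{Frobenius and the norm}

The definition of $\tQ$ involves only the $p$-th power of $\cL$, and this line bundle is equivariantly trivialized by $\Delta$. We use this to compare $\tQ$ with a constant module.

Let $C$ act on $\Z[X_i : i\in\Z/p]$ by $gX_i=X_{i+1}$, and let $s=\sum_iX_i$.

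\begin{lem}\label{lem:poly}
There are homogeneous polynomials $r$ and $c$ of degree $p$ such that $gr=r$ and
\[X_0^p-s^{p-1}X_0=r+(1-g)c.\]
\end{lem}

\begin{proof}
Let $r=(\sum_iX_i^p-s^p)/p$, which is integral and invariant. Then
\[N(X_0^p-s^{p-1}X_0-r)=\sum_iX_i^p-s^p-pr=0.\]
The polynomials of degree $p$ form a permutation module, so on them the kernel of $N$ is the image of $1-g$.
\end{proof}

For a homogeneous polynomial $h$ of degree $p$ and $1\le j\le f$, let
\begin{equation}\label{eq:hj}
h^{(j)}=[x_{01}^p/\Delta]\;h([t_{0j}],\ldots,[t_{p-1,j}])\in W(S).
\end{equation}
If $h=\prod_iX_i^{e_i}$ is a monomial, then $h^{(j)}=[\prod_ix_{ij}^{e_i}/\Delta]$. Since $\Delta$ is invariant, it follows that
\[g(h^{(j)})=(gh)^{(j)}\]
for all $h$. By (\ref{eq:rel}), the sum $\sum_i[t_{ij}]$ lies in $I_S$. Since $p-1\ge2$, formula (\ref{eq:witt}) shows that $(s^{p-1}X_0)^{(j)}$ is divisible by $p$. Lemma \ref{lem:poly} therefore gives
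\begin{equation}\label{eq:cong}
(X_0^p)^{(j)}\equiv r^{(j)}+(1-g)c^{(j)}\mod pW(S),
\end{equation}
with $r^{(j)}$ invariant. This congruence is our substitute for the approximate $\Delta$-linearity of \cite{Be}.

Define $W(S)$-linear maps $\lambda,\lambda_0:\sigma^*P\to W(S)/p$ by
\[\lambda(\gamma_{ij}^\sigma)=(X_i^p)^{(j)},\qquad
\lambda_0(\gamma_{ij}^\sigma)=\begin{cases}1&j=1\\0&j>1.\end{cases}\]
Both respect the relations (\ref{eq:rel}). For $\lambda$, this is because $\sum_i[t_{ij}]^p=\sigma(\sum_i[t_{ij}])$ lies in $\sigma(I_S)=pW(S)$. Both maps are equivariant, and they agree after base change along $W(S)\to W(k)$. From (\ref{eq:basis}) and the choice of the $\gamma_j$, we read off that
\[\ker\lambda=\tQ,\qquad\ker\lambda_0=\tQ_0\otimes_{\W}W(S).\]

\begin{lem}\label{lem:alpha}
There is an equivariant automorphism $\alpha$ of $\sigma^*P$ such that $\lambda_0\circ\alpha=\lambda$.
\end{lem}

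\begin{proof}
For $1\le j\le f$, let
\begin{equation}\label{eq:aj}
\xi_j=r^{(j)}\gamma_1^\sigma+(1-g)\big(c^{(j)}\gamma_1^\sigma\big)\in\sigma^*P.
\end{equation}
Since $r^{(j)}$ is invariant and $N\gamma_1=0$, we have $N\xi_j=0$. By (\ref{eq:cong}), $\lambda_0(\xi_j)=\lambda(\gamma_j^\sigma)$. Define a $W(S)$-linear map $\alpha$ by
\begin{equation}\label{eq:alpha}
\alpha(\gamma_{i1}^\sigma)=g^i\xi_1,\qquad
\alpha(\gamma_{ij}^\sigma)=\gamma_{ij}^\sigma+g^i\xi_j\quad(j>1).
\end{equation}
It respects (\ref{eq:rel}) because $N\xi_j=0$. It is equivariant by construction, and $\lambda_0\circ\alpha=\lambda$ because $\lambda$ and $\lambda_0$ are equivariant.

Modulo the maximal ideal of $W(S)$, the map $\alpha$ is a $k[C]$-linear endomorphism of $M^\sigma/p$. The coinvariants of this module have the basis $\gamma_1^\sigma,\ldots,\gamma_f^\sigma$. Each $\xi_j$ is a combination of the $\gamma_{i1}^\sigma$, so its class in the coinvariants is $\lambda_0(\xi_j)\gamma_1^\sigma$. This is $\gamma_1^\sigma$ for $j=1$ and zero for $j>1$. So $\alpha$ induces the identity on coinvariants. By Nakayama's lemma for the local rings $k[C]$ and $W(S)$, it is an automorphism.
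\end{proof}

\subsection{The display}

By Lemma \ref{lem:alpha}, $\alpha$ restricts to an isomorphism from $\tQ$ to $\tQ_0\otimes_{\W}W(S)$. Let $\alpha_0$ be the base change of $\alpha$ along $W(S)\to W(k)=\W$. It is an equivariant automorphism of $M^\sigma$. It preserves $\tQ_0$ because $\lambda$ and $\lambda_0$ have the same base change. Define
\[\Psi=\big((\Psi_0\circ\alpha_0^{-1})\otimes1\big)\circ\alpha:\tQ\longrightarrow P.\]
This is an equivariant isomorphism, and its base change to $W(k)$ is $\Psi_0$.

By Lemma \ref{lem:Psi}, we obtain a display over $S$ which lifts the display of $H$. It carries a semilinear action of $C$ which lifts the given action on $M$. By Theorem \ref{thm:zink}(a), it defines a $C$-symmetric deformation with Lie algebra $P/Q=\cL$. Let $\varphi:R\to S$ be its classifying map.

\subsection{Universality}

It remains to show that $\varphi$ is an isomorphism. By symmetry, it will be enough to test this along the fixed locus of $C$. Let
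\[S''=k[y_2,\ldots,y_f]/(y_2,\ldots,y_f)^2,\]
put $y_1=1$, and map $S$ onto $S''$ by $t_{ij}\mapsto y_j$.

\begin{lem}\label{lem:fixed}
The composite $R\to S\to S''$ is surjective.
\end{lem}

\begin{proof}
The definition of $\Psi$ involves a division by $p$, so we first pass to a torsion free ring. Let $\zeta$ be a primitive $p$-th root of unity and let $S'=\W[\zeta][\![y_2,\ldots,y_f]\!]$. The map $S\to S''$ factors through the map $S\to S'$ given by $t_{ij}\mapsto\zeta^iy_j$. Write $\mathcal W=W(\W[\zeta])\subseteq W(S')$.

The element $x_{01}^p/\Delta$ maps to $1$ in $S'$. By (\ref{eq:hj}) and homogeneity, $h^{(j)}$ maps to
\[[y_j]^p\,h([1],[\zeta],\ldots,[\zeta^{p-1}]).\]
Let $\beta_i$ be the image of $g^i\xi_1$ in $M^\sigma\otimes W(S')$. By (\ref{eq:aj}), $\beta_i$ lies in $M^\sigma\otimes\mathcal W$ and the image of $g^i\xi_j$ is $[y_j]^p\beta_i$. Since $[\zeta]^p=1$, we have $\lambda_0(\beta_i)=1$ in $\mathcal W/p$. Hence $p\beta_0$ and $\beta_i-\beta_0$ lie in $\tQ_0\otimes\mathcal W$. Over $S'$, formula (\ref{eq:alpha}) now gives the following values of $\alpha$ on the basis (\ref{eq:basis}):
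\begin{align*}
p\gamma_1^\sigma&\longmapsto p\beta_0,\\
\gamma_{i1}^\sigma-\gamma_1^\sigma&\longmapsto\beta_i-\beta_0,\\
\gamma_{ij}^\sigma-[y_j]^p\gamma_1^\sigma&\longmapsto\gamma_{ij}^\sigma+[y_j]^p(\beta_i-\beta_0)\qquad(j>1).
\end{align*}
The ring $W(S')$ has no $p$-torsion, so these vectors have uniquely determined coordinates in a basis of $\tQ_0$. The coordinates lie in $\mathcal W+\sum_{j>1}[y_j]^p\mathcal W$. Applying $\Psi_0\circ\alpha_0^{-1}$, we see that the same is true of the coordinates of $F\gamma_1$ and of $F_1(\gamma_{ij}-[t_{ij}]\gamma_1)$ in a basis of $M$.

Now pass to $W(S'')$. The ring $\mathcal W$ maps into $W(k)$, and $[y_j]^p$ maps to zero for $j>1$. So these coordinates lie in $W(k)$, and are therefore equal to their values at the closed point. Thus, over $S''$, the value of $F$ on $\gamma_1$ is the same as in $M$, and
\[F_1(\gamma_{i1}-\gamma_1)=V^{-1}(\gamma_{i1}-\gamma_1),\qquad
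F_1(\gamma_{ij}-[y_j]\gamma_1)=V^{-1}\gamma_{ij}\quad(j>1).\]
This is the display of Theorem \ref{thm:zink}(b) for the basis of $M$ formed by $\gamma_1$, the $\gamma_{i1}-\gamma_1$ and the $\gamma_{ij}$ with $j>1$. Its parameters $z$ are $0$ on the $\gamma_{i1}-\gamma_1$ and $y_j$ on the $\gamma_{ij}$. They span the maximal ideal of $S''$, so Lemma \ref{lem:theta} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sym}]
The map $\varphi$ induces a $k[C]$-linear map $L_1\to\cL_1$. The tautological map $M/pM\to\cL_1$ is an isomorphism, and it identifies the coinvariants of $\cL_1$ with $\cL\otimes_SS''$. By Lemma \ref{lem:fixed}, $L_1$ surjects onto these coinvariants. By Nakayama's lemma for $k[C]$, it surjects onto $\cL_1$.

Since $\cL=L\otimes_RS$, it follows that $R_1\to S/(p,\m_S^2)$ is surjective. Hence so is $\varphi$. Both $R$ and $S$ are power series rings over $\W$ in $n-1$ variables, so $\varphi$ is an isomorphism.
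\end{proof}

This finishes the proof of Proposition \ref{prop:key}, and with it the positive half of Theorem \ref{thm:main}.

\section{The quaternion group}\label{sec:Q8}

In this section, $p=2$ and $Q_8\subseteq\Sn$, so that $n\equiv2$ modulo $4$. The algebra
\[\mathbb H=\Q_2[Q_8]/(1+\qi^2)\]
is the quaternion division algebra over $\Q_2$, and it embeds in $\End(H)[1/2]$. The ring $\End(H)$ consists of the Galois invariants in the maximal order $\End(H_{\bar k})$. It therefore contains every element of $\mathbb H$ which is integral over $\Z_2$. In particular, it contains the units $(1\pm\qi\pm\qj\pm\qk)/2$.

\subsection{The fixed locus}

For a commutative ring $A$ with an action of $Q_8$, let $A_{Q_8}$ be the quotient by the ideal generated by all $ga-a$. By definition, $(E_*/2)_{Q_8}=B[u^{\pm1}]$, where $B$ is a quotient of $R/2$. We compute the two invariants of $B$ separately.

\begin{lem}\label{lem:emb}
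The embedding dimension of $B$ is $(n-2)/2$.
\end{lem}

\begin{proof}
The algebra $E_*/(2,\m^2)$ is generated by $L_1$ and $u^{-1}$. So its quotient $(B/\m_B^2)[u^{\pm1}]$ is cut out by the subspaces $(g-1)L_1$. These lie in $\m L_1$, and so they are annihilated by $\m$. Taking the part in degree $-2$ and using Lemma \ref{lem:theta}, we find that
\[\dim_kB/\m_B^2=\dim_k M\big/\big(2M+(1-\qi)M+(1-\qj)M\big).\]
The element $(1-\qi)^{-1}(1-\qj)=(1+\qi-\qj-\qk)/2$ is a unit in $\End(H)$, so $(1-\qj)M=(1-\qi)M$. Since $(1-\qi)^2=-2\qi$, this submodule contains $2M$ and has colength $n/2$. Hence $\dim_kB/\m_B^2=n/2$.
\end{proof}

\begin{lem}\label{lem:krull}
The Krull dimension of $B$ is at most $(n-2)/4$.
\end{lem}

\begin{proof}
The map $R\to B$ is unchanged by composition with $\phi_g$ for $g\in Q_8$. So the isomorphisms $h_g$ give an action of $Q_8$ on $\cH_B$ by automorphisms over $B$, and $-1$ acts as the inversion. The group schemes $\cH_B[2^r]$ are finite and flat over $B$. They form a $2$-divisible group of height $n$ over $\operatorname{Spec}B$ with an action of $Q_8$.

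Choose the $u_i$ so that the $2$-series of $\cH$ has leading term $u_hx^{2^h}$ modulo $(2,u_1,\ldots,u_{h-1})$, up to a unit, with $u_n=1$. Let $\mathfrak q$ be a prime ideal of $B$, and let $h$ be the least index such that $u_h\notin\mathfrak q$. At a geometric point over $\mathfrak q$, the connected part of the $2$-divisible group has height $h$. Its Tate module therefore has rank $n-h$. The rational Tate module is a vector space over $\mathbb H$, so that $4$ divides $n-h$.

Now suppose that $\mathfrak q$ contains $u_2,u_6,\ldots,u_{n-4}$. Then $h=n$, so $\mathfrak q$ is the maximal ideal. These are $(n-2)/4$ elements, and the claim follows from Krull's height theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Q8}(a)]
The first assertion is the content of the two lemmas. They show that $B$ is not regular if $n>2$.

The construction $A\mapsto A_{Q_8}$ commutes with localization and completion at a $Q_8$-stable prime of a noetherian ring. For a representation $U$, the ring $\Sym_k(U)_{Q_8}$ is the symmetric algebra on the coinvariants of $U$, so it is regular. If a linear model existed, the completed local ring of $B[u^{\pm1}]$ at $\m_B[u^{\pm1}]$ would therefore be regular. This ring is faithfully flat over $B$, so $B$ would be regular as well.
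\end{proof}

\subsection{Height two}\label{sec:two}

The remaining case is settled by the operator $1+\qi+\qj+\qk$, which appears in the last map of the duality resolution in \cite[Theorem 1.1.1]{Be}.

\begin{proof}[Proof of Theorem \ref{thm:Q8}(b)]
The operator is divisible by $2$ in $\End(H)$, so it annihilates $M/2M$.

For the other claim, we may assume that $k$ is algebraically closed. Then $H$ is the formal group of the curve $y^2+y=x^3$. Up to conjugacy, $Q_8$ is the Sylow $2$-subgroup of the automorphism group of this curve \cite[\S3.2]{Be}. By Strickland's formulas \cite[\S2.4 and \S5.3]{Be}, there are coordinates in which $1$, $\qi$, $\qj$ and $\qk$ act on $E_*/2$ by
\[u\mapsto\frac{u}{1+cu_1},\qquad u_1\mapsto\frac{u_1}{1+cu_1},\]
where $c$ runs through the four elements of $\F_4$. The sum $\sum_{c\in\F_4}c^e$ is zero for $e=0,1,2$ and is one for $e=3$. Therefore,
\[(1+\qi+\qj+\qk)(uu_1^r)=uu_1^r\sum_{c\in\F_4}(1+cu_1)^{-r-1}\equiv\binom{-r-1}{3}uu_1^{r+3}\mod u_1^{r+4}.\]
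So $u(c_0+c_1u_1+\cdots)$ is sent to $c_0uu_1^3$ modulo $u_1^4$. This is non-zero when $c_0\ne0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
If $G\cap\Sn$ does not contain $Q_8$, then $G_1$ is cyclic, and the conjecture was proved in Section \ref{sec:redp}. Suppose that it contains $Q_8$ and that the conjecture holds for $G$. Then $U=M/2M$ is a linear model, which contradicts Theorem \ref{thm:Q8}(a) if $n>2$. If $n=2$, the image of $\gamma$ in $E_{-2}/2$ is a unit annihilated by $1+\qi+\qj+\qk$. This contradicts Theorem \ref{thm:Q8}(b).
\end{proof}

\appendix

\section{The cohomology of $C_p$}\label{sec:app}

\begin{proof}[Proof of Corollary \ref{cor:coh}]
(a) Let $A=\Sym_{\W}(M)[\Delta^{-1}]$. By Noether's theorem, $A_0^G$ is noetherian and each $A_t$ is a finitely generated module over it. The ideal $\n$ is $G$-stable, so it is the only prime of $A_0$ above $\n^G$. Hence the $\n$-adic and $\n^G$-adic topologies on $A_t$ agree. By Theorem \ref{thm:main},
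\[E_t\cong A_t\otimes_{A_0^G}(A_0^G)^{\wedge}_{\n^G}.\]
This base change is flat, so it commutes with group cohomology and with Tate cohomology.

(b) Let $\bar\rho=\W[C_p]/(N)$, so that $M\cong\bar\rho^{\oplus f}$. We work in the stable category of $\W[C_p]$-lattices, in which projective modules are zero. Let $D=\W[X_i : i\in\Z/p]$ and $\delta=\prod_iX_i$. The homogeneous part $D_d$ is free over $\W[C_p]$ if $p\nmid d$. If $p\mid d$, it is the sum of $\W\delta^{d/p}$ and a free module. Consider the exact sequences of lattices
\[0\to D_{d-1}\xrightarrow{\ s\ }D_d\to\Sym^d(\bar\rho)\to0.\]
They show that $\Sym^d(\bar\rho)$ is stably $\W\delta^e$ if $d=pe$, is stably $\bar\rho\cdot\delta^e$ if $d=pe+1$, and is stably zero otherwise. For $d=pe+1$, one compares with the sequence for $d=1$ by multiplying by $\delta^e$. Therefore, the natural map
\[\W[\delta]\otimes(\W\oplus\bar\rho)\to\Sym(\bar\rho)\]
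is a stable isomorphism in each degree.

We have $\widehat H^*(C_p,\W)=k[b^{\pm1}]$. The sequence $0\to\W\to\W[C_p]\to\bar\rho\to0$ shows that a generator $a$ of $H^1(C_p,\bar\rho)$ is a stable isomorphism from a shift of $\W$ to $\bar\rho$. Stable isomorphisms are preserved by tensor products. Writing $\delta_j$ and $a_j$ for the classes coming from the $j$-th copy of $\bar\rho$, we obtain
\[\widehat H^*(C_p,\Sym_{\W}(M))\cong k[\delta_1,\ldots,\delta_f,b^{\pm1}]\otimes\Lambda(a_1,\ldots,a_f).\]
Here $a_j^2=0$ because $p$ is odd. With the basis chosen in Corollary \ref{cor:cyclic}, we have $\Delta=\delta_1$, and $\mu_j=\delta_j/\delta_1$ lies in $\n$ for $j>1$. The result follows by inverting $\Delta$ and completing as in part (a).
\end{proof}

\begin{thebibliography}{GHMR}

\bibitem[AF]{AF} G.~Almkvist and R.~Fossum, \emph{Decomposition of exterior and symmetric powers of indecomposable $\Z/p\Z$-modules in characteristic $p$ and relations to invariants}, Lecture Notes in Math. 641, Springer, 1978.

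\bibitem[Be]{Be} A.~Beaudry, \emph{Towards the homotopy of the $K(2)$-local Moore spectrum at $p=2$}, Adv. Math. 306 (2017); arXiv:1501.06082.

\bibitem[BHSZ]{BHSZ} A.~Beaudry, M.~A.~Hill, X.~D.~Shi and M.~Zeng, \emph{Models of Lubin--Tate spectra via Real bordism theory}, Adv. Math. 392 (2021).

\bibitem[BR]{BR} E.~Belmont and R.~Ray, \emph{Towards the $p=3$ Kervaire invariant problem: the $E_2$-page for the homotopy fixed points spectral sequence computing $\pi_*(E_6^{hC_9})$}, preprint, 2025.

\bibitem[DH]{DH} E.~S.~Devinatz and M.~J.~Hopkins, \emph{The action of the Morava stabilizer group on the Lubin--Tate moduli space of lifts}, Amer. J. Math. 117 (1995).

\bibitem[GHMR]{GHMR} P.~Goerss, H.-W.~Henn, M.~Mahowald and C.~Rezk, \emph{A resolution of the $K(2)$-local sphere at the prime $3$}, Ann. of Math. 162 (2005).

\bibitem[GM]{GM} V.~Gorbounov and M.~Mahowald, \emph{Formal completion of the Jacobians of plane curves and higher real $K$-theories}, J. Pure Appl. Algebra 145 (2000).

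\bibitem[GH]{GH} B.~H.~Gross and M.~J.~Hopkins, \emph{Equivariant vector bundles on the Lubin--Tate moduli space}, Contemp. Math. 158, Amer. Math. Soc., 1994.

\bibitem[He]{He} T.~Hewett, \emph{Finite subgroups of division algebras over local fields}, J. Algebra 173 (1995).

\bibitem[Hi]{Hi} M.~A.~Hill, \emph{Computational methods for higher real $K$-theory with applications to tmf}, Ph.D. thesis, MIT, 2006.

\bibitem[KP]{KP} M.~Kisin and G.~Pappas, \emph{Integral models of Shimura varieties with parahoric level structure}, Publ. Math. IH\'ES 128 (2018).

\bibitem[La]{La} T.~Lawson, \emph{Structured ring spectra and displays}, Geom. Topol. 14 (2010).

\bibitem[LT]{LT} J.~Lubin and J.~Tate, \emph{Formal moduli for one-parameter formal Lie groups}, Bull. Soc. Math. France 94 (1966).

\bibitem[Na]{Na} L.~S.~Nave, \emph{The Smith--Toda complex $V((p+1)/2)$ does not exist}, Ann. of Math. 171 (2010).

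\bibitem[Ra]{Ra} D.~C.~Ravenel, \emph{Toward higher chromatic analogs of elliptic cohomology}, in Elliptic cohomology, London Math. Soc. Lecture Note Ser. 342, 2007.

\bibitem[Zi]{Zi} T.~Zink, \emph{The display of a formal $p$-divisible group}, Ast\'erisque 278 (2002).

\end{thebibliography}

\end{document}
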